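\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\left\langle #1 \right\rangle}
\newcommand{\size}{\operatorname{size}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\SW}{\mathcal{SW}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\title{Structure preservation without moment assumptions:\\ a Kadison--Singer theorem for the Wasserstein distance}
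\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an isotropic measure $\mu$ on $\R^d$, supported in a ball of radius $C\sqrt d$, can be replaced by $O(d)$ equally weighted points of its support while all of its one-dimensional marginals are approximately retained. For every $m\geq c_1d$ there are points $x_1,\dots,x_m$ for which
\[
\sup_{\theta\in S^{d-1}}\mathcal W_2\Big(\frac1m\sum_{i=1}^m\delta_{\inr{x_i,\theta}},\,\mu^\theta\Big)\leq c_2\left(\frac dm\right)^{1/4}\log^{1/2}\left(\frac md\right),
\]
where $c_1,c_2$ depend only on $C$. Up to the logarithm, this is the rate that Bartl and Mendelson obtained for a random sample under a fourth moment assumption. Here no moment beyond the second is used, and in this generality a random sample may need $d\log d$ points.

The result follows from a nonlinear form of the Kadison--Singer theorem: a frame of short vectors can be split into two halves that have, in every direction, almost the same list of coefficients. The proof is combinatorial and does not rely on the theorem of Marcus, Spielman and Srivastava.
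\end{abstract}

\section{Introduction}\label{sec:intro}

How many points does it take to imitate a probability measure $\mu$ on $\R^d$? If the error is measured in the Wasserstein distance $\mathcal W_2$, the answer is typically exponential in $d$. A more useful requirement is that only the marginals be imitated. Let $X$ be distributed according to $\mu$, write $\mu^\theta$ for the law of $\inr{X,\theta}$, and consider the \emph{max-sliced Wasserstein distance}
\[
\SW_2(\nu,\mu)=\sup_{\theta\in S^{d-1}}\mathcal W_2(\nu^\theta,\mu^\theta)
=\sup_{\theta\in S^{d-1}}\big\|F^{-1}_{\nu^\theta}-F^{-1}_{\mu^\theta}\big\|_{L_2(0,1)}.
\]
Suppose that $\nu=\frac1m\sum_{i=1}^m\delta_{x_i}$ and that $\SW_2(\nu,\mu)$ is small. Then, in every direction, the non-decreasing rearrangement $(\inr{x_i,\theta}^\sharp)_{i=1}^m$ follows the quantiles of $\inr{X,\theta}$.

Bartl and Mendelson \cite{BM} proved that this occurs for the empirical measure $\mu_m$ of a random sample whose size is proportional to $d$. If $X$ is centred and isotropic and its marginals are bounded in $L_q$ for some $q>4$, then with high probability
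\begin{equation}\label{eq:BM}
\SW_2(\mu_m,\mu)\leq c\left(\rho_{d,m}^{1/2}+\left(\frac dm\right)^{1/4}\right).
\end{equation}
Here $\rho_{d,m}$ is the operator norm error of the sample covariance matrix, which is controlled in \cite{Tik}. For $q=4$ they obtain the same estimate with an additional factor $\log(m/d)$ in the second term. Boedihardjo \cite{Boe} replaced the moment assumption by a bound $\|X\|_2\leq r$. For a symmetric $X$ whose covariance is at most the identity, he showed that the symmetrized sample has an error of order at most $(r^2\log(m)/m)^{1/4}$ once $m\geq r^2\log m$.

That logarithm is genuine. If $X$ is uniform on $\{\pm\sqrt d\,e_j\}_{j=1}^d$, a sample of size $\frac12d\log d$ is likely to miss one of the axes, and then $\SW_2(\mu_m,\mu)\geq1$. However, the fault here lies with the sample, since $2d$ well-chosen points reproduce $\mu$ exactly. One is led to ask whether the moment assumption has anything to do with structure preservation itself.

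\begin{tcolorbox}
\begin{Question}\label{qu:main}
Let $\mu$ be an arbitrary isotropic measure supported in $C\sqrt d\,B_2^d$. Are there $O(d)$ points in its support whose uniform measure is close to $\mu$ in $\SW_2$?
\end{Question}
\end{tcolorbox}

Closeness in $\SW_2$ forces closeness of the second moments, and this small part of Question \ref{qu:main} is already deep. It is answered by the solution of the Kadison--Singer problem due to Marcus, Spielman and Srivastava \cite{MSS}; see \cite{NOU}. Question \ref{qu:main} asks for the entire distribution of each marginal.

We show that the answer is yes. Let $\cF$ be the class of functions $\Phi\colon\R\to\R$ that satisfy
\[
\Phi(0)=0\quad\text{and}\quad|\Phi(s)-\Phi(t)|\leq(|s|+|t|)\,|s-t|.
\]
It contains $t^2$, and also $g(t|t|)$ for every $1$-Lipschitz $g$ that vanishes at $0$.

\begin{tcolorbox}
\begin{Theorem}\label{thm:select}
There are absolute constants $c_1,c_2$ for which the following holds. Let $X$ be distributed according to $\mu$. Assume that $\E\inr{X,\theta}^2\leq1$ for every $\theta\in S^{d-1}$ and that $\|X\|_2\leq r$ almost surely. Let $m\geq c_1r^2$ and set $\Delta=r^2/m$.

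Then there are $x_1,\dots,x_m$ in the support of $\mu$, not necessarily distinct, such that $\nu=\frac1m\sum_{i=1}^m\delta_{x_i}$ satisfies
\begin{equation}\label{eq:select.W}
\SW_2(\nu,\mu)\leq c_2\,\Delta^{1/4}\log^{1/2}\left(\frac1\Delta\right).
\end{equation}
Moreover,
\begin{equation}\label{eq:select.Phi}
\sup_{\theta\in S^{d-1}}\sup_{\Phi\in\cF}\left|\frac1m\sum_{i=1}^m\Phi(\inr{x_i,\theta})-\E\Phi(\inr{X,\theta})\right|\leq c_2\sqrt\Delta\,\log\left(\frac1\Delta\right).
\end{equation}
\end{Theorem}
\end{tcolorbox}

The dimension plays no role in Theorem \ref{thm:select}, and in the setting of Question \ref{qu:main} one has $\Delta\sim d/m$. The points are found by repeated halving. The halving step is our main result.

\begin{tcolorbox}
\begin{Theorem}\label{thm:KS}
There is an absolute constant $c$ for which the following holds. Let $0<\delta\leq\frac12$ and let $x_1,\dots,x_{2n}\in\R^d$ satisfy
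\[
\max_i\|x_i\|_2^2\leq\delta\quad\text{and}\quad\sup_{\theta\in S^{d-1}}\sum_{i=1}^{2n}\inr{x_i,\theta}^2\leq1.
\]
Then there is a set $I$, containing exactly one index from each pair $\{2l-1,2l\}$, such that for every $\theta\in S^{d-1}$ and every $\Phi\in\cF$,
\begin{equation}\label{eq:KS.Phi}
\left|\sum_{i\in I}\Phi(\inr{x_i,\theta})-\sum_{i\notin I}\Phi(\inr{x_i,\theta})\right|\leq c\sqrt\delta\,\log\left(\frac1\delta\right).
\end{equation}
In particular, for every $\theta\in S^{d-1}$,
\begin{equation}\label{eq:KS.W}
\left\|(\inr{x_i,\theta})_{i\in I}^\sharp-(\inr{x_i,\theta})_{i\notin I}^\sharp\right\|_2\leq c\,\delta^{1/4}\log^{1/2}\left(\frac1\delta\right).
\end{equation}
At least a fraction $e^{-\delta n}$ of the $2^n$ possible sets $I$ have these properties.
\end{Theorem}
\end{tcolorbox}

\begin{Remark}
The proof also applies to $k$-dimensional marginals, for any fixed $k$. In addition, the bound on $\|X\|_2$ can be traded for uniform integrability of the squared marginals. Both facts are presented in Section \ref{sec:variations}.
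\end{Remark}

\subsubsection*{On the optimality of Theorems \ref{thm:select} and \ref{thm:KS}}

The restriction $m\geq c_1r^2$ is necessary. The estimates \eqref{eq:select.Phi} and \eqref{eq:KS.Phi} are sharp up to the logarithmic factor, already for $\Phi(t)=t^2$ (see Section \ref{sec:lower}). We do not know whether that factor can be removed.

The exponent $1/4$ in \eqref{eq:select.W} is the one in \eqref{eq:BM}, where it is optimal. For chosen points we only show that it cannot exceed $1/2$. Finally, both theorems are existence statements, and we make no claim about finding the points efficiently.

\subsubsection*{Why Theorem \ref{thm:KS} goes beyond Kadison--Singer}

Weaver \cite{Wea} showed that the Kadison--Singer problem is equivalent to a statement on partitions of frames. That statement was proved in \cite{MSS}: it gives \eqref{eq:KS.Phi} for the single function $\Phi(t)=t^2$, with the better error $c\sqrt\delta$. Versions in which one index is selected from each pair can be found in \cite{Bow}. An earlier result in the same spirit, for weighted subsets, is due to Batson, Spielman and Srivastava \cite{BSS}.

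In the quadratic case the two halves have almost the same Euclidean norm in every direction. By \eqref{eq:KS.W}, one can also make them almost the same \emph{vector}, up to a permutation that depends on the direction. For instance, if $\|\cdot\|$ is any permutation invariant norm on $\R^n$ that is dominated by $\|\cdot\|_2$, then the norms of the two halves differ by at most the right-hand side of \eqref{eq:KS.W}. One partition serves all such norms.

The arguments in \cite{BSS,MSS} work with eigenvalues. They apply because the supremum over $\theta$ is an operator norm, and for a general $\Phi$ there is no matrix whose spectrum could be tracked. Nor can one simply use random signs, which incur a factor $\sqrt{\log d}$ even in the quadratic case (see \cite{Rud} for the matching upper bound).

There has been much recent progress on the homogeneous functions $\Phi(t)=|t|^p$. Reis and Rothvoss \cite{RR} constructed weighted discretizations of linear size for $p=1$. Discretizations of optimal size, including ones with equal weights, are now available for other values of $p$ \cite{DK1,DK2,Sim,PT}. Those results concern $L_p$ norms. As far as we know, the distributions of the marginals have so far been treated only through random sampling \cite{BM,BM2,Boe}.

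\subsection{A warm up exercise, and highlights of the argument}

Set $K=1/\delta$ and $b_i=\sqrt K x_i$. Thus $\|b_i\|_2\leq1$, and we seek signs $s_i$ for which $|\sum_is_i\Phi(\inr{b_i,\theta})|$ is at most of order $\sqrt K\log K$.

Suppose first that the $b_i$ are unit vectors, any two of which are equal or orthogonal. They form groups of at most $K$ equal vectors, and it suffices that $|\sum_{i\in G}s_i|\leq c\sqrt K$ for each group $G$. Random signs violate this condition somewhere when there are many groups. But each condition is likely to hold and involves only a few signs, so all of them can be met. This is the type of situation that the Lov\'asz Local Lemma handles. It was used in this way by Bilu and Linial \cite{BL} for signings of graphs, where the graph supplies the locality.

A general frame comes with no locality. A large coefficient $\inr{b_i,\theta}$ may be the sum of very many weak correlations, and a graph that records them has unbounded degrees. The proof manufactures locality in three steps. Let $P$ be the Gram matrix of the $b_i$.

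\begin{description}
\item{$(1)$} At resolution $2^{-j}$, the vector $(\inr{b_i,\theta})_i$ equals $2^{-j}P\alpha_j$ for an integer vector $\alpha_j$. The costs $4^{-j}\|\alpha_j\|_1$ are summable, so nothing is lost by having many scales.
\item{$(2)$} Rounding $\alpha$ at random, one binary digit at a time, expresses $P\alpha$ through sums of columns of $P$ with \emph{independent} signs. In such a sum, two columns interact only through the overlap of their squares. The columns can be clustered so that each cluster carries a large total weight of spanning trees and different clusters hardly interact. There are few such clusters through any given index.
\item{$(3)$} The digits are reassembled, and small entries are discarded after each one. This breaks the large entries of $P\alpha$ into disjoint pieces from a fixed dictionary. Given one point of each piece, describing all of them takes about $\|\alpha\|_1\log K$ bits.
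\end{description}
The Local Lemma then produces signs that are balanced on every piece in the dictionary, and a chaining argument completes the proof.

Several ingredients are classical. Step $(1)$ is the perceptron algorithm \cite{Nov} with decreasing step size. The rounding combines Maurey's empirical method \cite{Pis} with binary rounding as in \cite{LSV}. The clusters are those that appear in the study of the strength of a network \cite{Cun}. They are counted with the tree bound that underlies the cluster expansion \cite{KP}.

\section{Theorem \ref{thm:select} and Theorem \ref{thm:KS} --- Proofs}\label{sec:proofs}

First, some \emph{notation}. We write $[N]=\{1,\dots,N\}$. The symbol $|\cdot|$ stands for the cardinality of a set and for the Euclidean norm on $\R^k$. For $t>0$ let $[y]_t=y\,1_{\{|y|>t\}}$, applied coordinatewise to vectors. Constants $c,c_1,\dots$ may change from line to line. They are absolute in Sections \ref{sec:greedy}--\ref{sec:encoding}, and from Section \ref{sec:signs} on they may depend on $k$ and on nothing else.

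\subsection{Preliminary estimates}

Treating $k$-dimensional marginals requires no extra work, so we do that from the start. Let $\cF_k$ consist of all $\Phi\colon\R^k\to\R$ with
\[
\Phi(0)=0\quad\text{and}\quad|\Phi(x)-\Phi(y)|\leq(|x|+|y|)\,|x-y|.
\]
If $\Phi\in\cF_k$, then $|\Phi(x)|\leq|x|^2$, and $\lambda^{-2}\Phi(\lambda\,\cdot)\in\cF_k$ for every $\lambda>0$.

\begin{Lemma}\label{lem:W2}
If $\tau,\tau'$ are probability measures on $\R^k$ with finite second moments, then
\[
\mathcal W_2^2(\tau,\tau')\leq2\sup_{\Phi\in\cF_k}\left|\int\Phi\,d\tau-\int\Phi\,d\tau'\right|.
\]
\end{Lemma}

\begin{proof}
The bijection $T(x)=|x|x$ satisfies $|T(x)-T(y)|\leq(|x|+|y|)|x-y|$ and
\[
\inr{T(x)-T(y),x-y}=\tfrac12(|x|+|y|)\left(|x-y|^2+(|x|-|y|)^2\right)\geq\tfrac12|x-y|^3.
\]
Hence $|x-y|^2\leq2|T(x)-T(y)|$, and $\mathcal W_2^2(\tau,\tau')$ is at most twice the $\mathcal W_1$ distance between the images of $\tau$ and $\tau'$ under $T$. Now apply the Kantorovich--Rubinstein duality, noting that $g\circ T\in\cF_k$ whenever $g$ is $1$-Lipschitz and $g(0)=0$.
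\end{proof}

Both main results are derived from the next statement.

\begin{Theorem}\label{thm:core}
Let $k\geq1$, $K\geq2$ and $N=2n$. Let $b_1,\dots,b_N\in\R^d$ satisfy $\|b_i\|_2\leq1$ and $\sum_i\inr{b_i,\theta}^2\leq K$ for every $\theta\in S^{d-1}$. Let $\eps_1,\dots,\eps_n$ be independent uniform signs and set $s_{2l-1}=\eps_l$, $s_{2l}=-\eps_l$.

With probability at least $e^{-n/K}$, for all $\theta_1,\dots,\theta_k\in S^{d-1}$ and all $\Phi\in\cF_k$,
\[
\left|\sum_{i=1}^Ns_i\Phi\big(\inr{b_i,\theta_1},\dots,\inr{b_i,\theta_k}\big)\right|\leq c(k)\,K^{\frac k{k+1}}\log K.
\]
\end{Theorem}

The left-hand side never exceeds $kK$, so we may assume that $K\geq20^{k+1}$. Let $B$ be the matrix whose rows are the $b_i$, set $P=BB^T$, and denote the columns of $P$ by $p_v$. The matrix $P$ is symmetric, and
\begin{equation}\label{eq:P}
|P_{iv}|\leq1,\qquad\sum_{i=1}^NP_{iv}^2\leq K\qquad\text{for every }v\in[N].
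\end{equation}
For $y\in\R^N$ put
\[
\Psi(y)=\sum_{i=1}^N\min\{|y(i)|^3,1\}.
\]
The exponent $3$ is used only because it exceeds $2$, which makes $\Psi$ summable over scales.

\subsection{A greedy expansion}\label{sec:greedy}

\begin{Lemma}\label{lem:greedy}
For every $\theta\in S^{d-1}$ there are $\alpha_j\in\Z^N$, $j\geq0$, with $\alpha_0=0$, such that
\[
\|2^jB\theta-P\alpha_j\|_\infty\leq1\ \text{ for every }j,\qquad\sum_{j\geq0}4^{-j}\|\alpha_j\|_1\leq2,\qquad\sum_{j\geq0}4^{-j}\Psi(P\alpha_j)\leq cK.
\]
\end{Lemma}

\begin{proof}
Let $\rho_0=\theta$, so that $\|B\rho_0\|_\infty\leq1$. For $j\geq1$ start from $\rho=\rho_{j-1}$. As long as some $v$ satisfies $|\inr{b_v,\rho}|>2^{-j}$, replace $\rho$ by $\rho-2^{-j}\operatorname{sgn}(\inr{b_v,\rho})b_v$. Each replacement lowers $\|\rho\|_2^2$ by at least $4^{-j}$. The procedure therefore stops, after $n_j$ steps, at a vector $\rho_j$ with $\|B\rho_j\|_\infty\leq2^{-j}$. Moreover, the numbers $\beta_j=4^{-j}n_j$ satisfy $\sum_j\beta_j\leq1$.

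Write $\rho_{j-1}-\rho_j=2^{-j}B^T\gamma_j$, where $\gamma_j\in\Z^N$ and $\|\gamma_j\|_1\leq n_j$, and set $\alpha_j=2\alpha_{j-1}+\gamma_j$. Then $2^jB\theta-P\alpha_j=2^jB\rho_j$, which gives the first claim. The second holds because $4^{-j}\|\alpha_j\|_1\leq\sum_{l\leq j}2^{l-j}\beta_l$.

For the third, let $x_j=B(\rho_{j-1}-\rho_j)$. We have $\|x_j\|_\infty\leq3\cdot2^{-j}$ and
\[
\|x_j\|_2^2\leq K\|\rho_{j-1}-\rho_j\|_2^2=K2^{-j}\inr{\gamma_j,x_j}\leq3K\beta_j.
\]
Thus $\|x_j\|_3^3\leq9K2^{-j}\beta_j$. Since $B\rho_j=\sum_{l>j}x_l$, the triangle inequality and Jensen's inequality give
\[
2^j\|B\rho_j\|_3^3\leq9K\Big(\sum_{l>j}2^{(j-l)/3}\beta_l^{1/3}\Big)^3\leq cK\sum_{l>j}2^{(j-l)/3}\beta_l,
\]
and the sum of these terms over $j$ is at most $cK$. Finally,
\[
4^{-j}\Psi(P\alpha_j)\leq4\cdot4^{-j}\Psi(2^jB\theta)+4\cdot2^j\|B\rho_j\|_3^3.
\]
As $\sum_j4^{-j}\min\{8^j|t|^3,1\}\leq ct^2$ for every $t$, the first terms add up to at most $c\|B\theta\|_2^2\leq cK$.
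\end{proof}

\subsection{Local codes}

The dictionary will be subject to a Kraft inequality at each index separately. In other words, specifying one point of a piece is free of charge.

\begin{Definition}\label{def:code}
A \emph{code} with values in $\R^q$ is a finite set $\cC$ of \emph{words}. Each word $w$ carries a non-zero function $f_w\colon[N]\to\R^q$, whose support is denoted by $S_w$, and a \emph{length} $\ell(w)$. Distinct words may carry the same function. We require that
\begin{description}
\item{(C1)} $\sum_{w:\,i\in S_w}e^{-\ell(w)}\leq1$ for every $i\in[N]$;
\item{(C2)} $\ell(w)\geq\min\{\|f_w\|_\infty,K\}$ for every $w$, where $\|f_w\|_\infty=\max_i\|f_w(i)\|_\infty$.
\end{description}
For $W\subset\cC$ set
\[
f_W=\sum_{w\in W}f_w,\qquad\ell(W)=\sum_{w\in W}\ell(w),\qquad\size(W)=\sum_{w\in W}|S_w|.
\]
We call $W$ \emph{disjoint} if the supports of its words are pairwise disjoint.
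\end{Definition}

In the constructions below, a candidate word whose function vanishes identically is discarded.

Given symmetric non-negative weights $\omega$ on the pairs of a finite set $C$, let $\tau_\omega(C)$ be the sum, over all spanning trees on $C$, of the product of the weights of the edges. For a singleton, $\tau_\omega(C)=1$. The following estimate is the standard tree bound of \cite{KP}.

\begin{Lemma}\label{lem:tree}
Let $\mathcal O$ be a finite set with weights $\omega$, and let $z,a\colon\mathcal O\to[0,\infty)$ satisfy
\[
\sum_{o'\neq o}\omega(o,o')z(o')e^{a(o')}\leq a(o)\quad\text{for every }o\in\mathcal O.
\]
Then for every $o\in\mathcal O$,
\[
\sum_{C\subset\mathcal O:\ o\in C}\tau_\omega(C)\prod_{o'\in C\setminus\{o\}}z(o')\leq e^{a(o)}.
\]
\end{Lemma}

\begin{proof}
Let $Z_h(o)$ be the contribution of the trees that have height at most $h$ when rooted at $o$, so that $Z_0(o)=1$. A tree of height at most $h+1$ is determined by the children of the root and by the trees that hang from them. Ignoring the requirement that those trees be disjoint,
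\[
Z_{h+1}(o)\leq\prod_{o'\neq o}\big(1+\omega(o,o')z(o')Z_h(o')\big).
\]
By induction, $Z_h(o)\leq e^{a(o)}$ for every $h$.
\end{proof}

Codes can be combined. The overhead for the total size of the supports can be made small, at a logarithmic price per word.

\begin{Lemma}\label{lem:merge}
Let $\cC_1,\dots,\cC_q$ be real-valued codes and $0<\kappa\leq1$. Let $F\colon\R^q\to\R^{q'}$ satisfy $\|F(x)\|_\infty\leq\|x\|_1$. There is a code $\cC$ with the following property. For any $W_1\subset\cC_1,\dots,W_q\subset\cC_q$ there is a disjoint $W\subset\cC$ such that
\[
f_W(i)=F\big(f_{W_1}(i),\dots,f_{W_q}(i)\big)\quad\text{for every }i,
\]
$|W|\leq\sum_a|W_a|$, $\size(W)\leq\sum_a\size(W_a)$, and
\[
\ell(W)\leq\sum_{a=1}^q\Big(\ell(W_a)+|W_a|\log\frac q\kappa+\kappa\size(W_a)\Big).
\]
\end{Lemma}

\begin{proof}
Let $\mathcal O$ be the disjoint union of the $q$ codes, and join two words if their supports intersect. The words of $\cC$ are the connected sets $\Gamma\subset\mathcal O$. The function of $\Gamma$ is $F(f_{\Gamma\cap\cC_1},\dots,f_{\Gamma\cap\cC_q})$, and its length is
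\[
\sum_{w\in\Gamma}\Big(\ell(w)+\log\frac q\kappa+\kappa|S_w|\Big).
\]
Condition (C2) is inherited because $t\mapsto\min\{t,K\}$ is non-decreasing and subadditive.

To verify (C1), let $\omega$ be the indicator of adjacency, and set $a(w)=\kappa|S_w|$ and $z(w)=\frac\kappa qe^{-\ell(w)-a(w)}$. By (C1) for the given codes,
\[
\sum_{w:\,i\in S_w}z(w)e^{a(w)}\leq\kappa\quad\text{for every }i.
\]
Summing this over $i\in S_w$ shows that the assumption of Lemma \ref{lem:tree} holds. If $i$ lies in the support of the word $\Gamma$, then $i\in S_w$ for some $w\in\Gamma$. Also, $\tau_\omega(\Gamma)\geq1$ for a connected set. Hence the sum in (C1) is at most
\[
\sum_{w:\,i\in S_w}\ \sum_{\Gamma\ni w}\tau_\omega(\Gamma)\prod_{w'\in\Gamma}z(w')\leq\sum_{w:\,i\in S_w}z(w)e^{a(w)}\leq1.
\]

Given $W_1,\dots,W_q$, let $W$ consist of the connected components of their disjoint union. All the words whose support contains a given index belong to one component. Since $F(0)=0$, the claims follow.
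\end{proof}

\subsection{Random sums of columns are local}

From here on, the weight of a pair of distinct indices $u,v\in[N]$ is
\[
\omega(u,v)=\sum_{i=1}^NP_{iu}^2P_{iv}^2.
\]
By \eqref{eq:P}, $\sum_v\omega(u,v)\leq K^2$ for every $u$. For $r\geq1$, call a non-empty set $C\subset[N]$ \emph{$r$-tight} if $\tau_{r\omega}(C)\geq1$. Lemma \ref{lem:tree}, applied to the weights $r\omega$ with $a=1$ and $z=(erK^2)^{-1}$, shows that tight sets are few:
\begin{equation}\label{eq:few}
\sum_{C\ r\text{-tight},\ v\in C}(erK^2)^{-|C|}\leq1\quad\text{for every }v\in[N].
\end{equation}
Nevertheless, every set breaks into tight sets that barely interact. The \emph{cross weight} of a partition is the total weight of the unordered pairs that it separates.

\begin{Lemma}\label{lem:cluster}
Every $T\subset[N]$ has a partition into $r$-tight sets whose cross weight, with respect to $\omega$, is at most $|T|/r$.
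\end{Lemma}

\begin{proof}
Assume that $T\neq\emptyset$ and work with the weights $r\omega$. Choose a partition that minimizes the cross weight minus the number of classes. Comparison with the partition into one class shows that its cross weight is at most $|T|-1$. Comparison with its refinements shows that each of its classes has the following property:
\begin{equation}\label{eq:strength}
\text{every partition into $q$ parts has cross weight at least }q-1.
\end{equation}

It remains to prove that a weighted graph $G$ on $h$ vertices that satisfies \eqref{eq:strength} has $\tau(G)\geq1$. This is clear when $h=1$. For $h\geq2$, let $G/e$ be obtained by contracting the edge $e$ and adding the weights of parallel edges. Counting pairs formed by a spanning tree and one of its edges, we get
\[
(h-1)\,\tau(G)=\sum_e\operatorname{weight}(e)\,\tau(G/e).
\]
Each $G/e$ inherits \eqref{eq:strength}, so $\tau(G/e)\geq1$ by induction. The total weight is at least $h-1$, by \eqref{eq:strength} for the partition into singletons.
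\end{proof}

\begin{Lemma}\label{lem:local}
Let $T\subset[N]$ be partitioned as in Lemma \ref{lem:cluster}. Let $(\sigma_v)_{v\in T}$ be independent uniform signs, and for each class $C$ set $g_C=\sum_{v\in C}\sigma_vp_v$. For every $t>0$,
\[
\E\left|\Big\{i:\Big|\sum_Cg_C(i)-\sum_C[g_C(i)]_t\Big|>2t\Big\}\right|\leq\frac{2|T|}{rt^4}
\qquad\text{and}\qquad
\E\sum_C\big|\operatorname{supp}[g_C]_t\big|\leq\frac{K|T|}{t^2}.
\]
\end{Lemma}

\begin{proof}
The second claim follows from Chebyshev's inequality and \eqref{eq:P}.

For the first, fix $i$ and let $Y_C=g_C(i)-[g_C(i)]_t$. These variables are independent and symmetric, $|Y_C|\leq t$, and $\E Y_C^2\leq\sum_{v\in C}P_{iv}^2$. Put
\[
U=\sum Y_CY_{C'}\quad\text{and}\quad V=\sum Y_C^2Y_{C'}^2,
\]
where both sums run over unordered pairs of distinct classes. Then $\E U^2=\E V\leq\omega_i$, where $\omega_i$ is the sum of $P_{iu}^2P_{iv}^2$ over the separated pairs $\{u,v\}$.

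Let $Q=\sum_CY_C^2$ and note that $Q^2\leq t^2Q+2V$. Thus $Q>2t^2$ implies $V>t^4$. If instead $Q\leq2t^2$ and $|\sum_CY_C|>2t$, then $U>t^2$. Therefore
\[
\PP\Big(\Big|\sum_CY_C\Big|>2t\Big)\leq\frac{2\omega_i}{t^4}.
\]
Finally, $\sum_i\omega_i$ is the cross weight, which is at most $|T|/r$.
\end{proof}

\subsection{Encoding the large entries of $P\alpha$}\label{sec:encoding}

The next proposition is the key to the proof. Note that the code does not depend on $\alpha$, and that neither $N$ nor $L$ appears in the estimates.

\begin{Proposition}\label{prop:encode}
For every integer $L\geq2$ there is a real-valued code $\cC$ for which the following holds. If $\alpha\in\Z^N$ and $R=\|\alpha\|_1\leq2^{L-2}$, then there are a disjoint $W\subset\cC$ and a set $\cE\subset[N]$ such that
\[
|f_W(i)-(P\alpha)(i)|\leq1\quad\text{for every }i\notin\cE,
\]
and
\[
|\cE|\leq\frac{cR}K,\qquad|W|\leq cR,\qquad\ell(W)+\frac{\size(W)}K\leq c\left(R\log K+\frac{\Psi(P\alpha)}K\right).
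\]
\end{Proposition}

\begin{proof}
For $l\geq0$ set
\[
\eta_l=6^{-l},\qquad t_l=12^{-l-1},\qquad r_l=Kt_l^{-4},\qquad\kappa_l=K^{-1}6^{-3l},
\]
and
\[
\lambda_l=\log\big(4er_lK^3t_l^{-2}\big)+\min\{2^l,K\}.
\]
Observe that $2^{l+1}t_l=\eta_{l+1}$.

\medskip\noindent\emph{Step 1: the code.}
Let $\mathcal B_l$ consist of the pairs $(C,\sigma)$, where $C$ is $r_l$-tight and $\sigma\in\{-1,1\}^C$. Such a word carries the function $2^l[\sum_{v\in C}\sigma_vp_v]_{t_l}$ and has length $\lambda_l|C|$. The function is bounded by $2^l|C|$, so (C2) holds.

If $i$ is in the support of this word, then $t_l^2\leq|C|\sum_{v\in C}P_{iv}^2$ by the Cauchy--Schwarz inequality. Since $|C|2^{|C|}\leq4^{|C|}$, the sum in (C1) is at most
\[
\frac1{t_l^2}\sum_vP_{iv}^2\sum_{C\ r_l\text{-tight},\ v\in C}\big(4e^{-\lambda_l}\big)^{|C|}.
\]
We have $4e^{-\lambda_l}\leq(t_l^2/K)(er_lK^2)^{-1}$, so by \eqref{eq:few} the inner sum is at most $t_l^2/K$. By \eqref{eq:P}, condition (C1) follows, and $\mathcal B_l$ is a code.

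Let $\cC_L$ be empty. For $l=L-1,\dots,0$, let $\cC_l$ be the code obtained by applying Lemma \ref{lem:merge} to $\mathcal B_l$ and $\cC_{l+1}$, with $\kappa=\kappa_l$ and $F(a,b)=[a+b]_{4\eta_{l+1}}$. Set $\cC=\cC_0$.

\medskip\noindent\emph{Step 2: random rounding.}
We may assume that $\alpha\neq0$. Let $\alpha^{(0)}=\alpha$. Given $\alpha^{(l)}\in2^l\Z^N$, let $T_l$ be the set of $v$ for which $\alpha^{(l)}(v)\notin2^{l+1}\Z$. Draw new independent uniform signs $(\sigma_{l,v})_{v\in T_l}$ and set
\[
\alpha^{(l+1)}=\alpha^{(l)}-2^l\sum_{v\in T_l}\sigma_{l,v}e_v\in2^{l+1}\Z^N.
\]
No coordinate crosses zero in such a step, so $\E\|\alpha^{(l)}\|_1=R$ for every $l$. Consequently,
\begin{equation}\label{eq:Tl}
\E|T_l|\leq2^{-l}R\qquad\text{and}\qquad\PP\big(\alpha^{(L)}\neq0\big)\leq2^{-L}R\leq\tfrac14.
\end{equation}
Let $y_l=P\alpha^{(l)}$, and write $y=y_0=P\alpha$. The sequence $(y_l)$ is a martingale, and by \eqref{eq:P},
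\begin{equation}\label{eq:mart}
\E\|y_l-y\|_2^2\leq\sum_{l'<l}4^{l'}K\,\E|T_{l'}|\leq2^lKR.
\end{equation}

For $l<L$, partition $T_l$ into $r_l$-tight sets by Lemma \ref{lem:cluster}, before the signs of level $l$ are drawn. The classes, together with their signs, form a set of words $V_l\subset\mathcal B_l$ with $|V_l|\leq|T_l|$ and $\ell(V_l)\leq\lambda_l|T_l|$. Apply Lemma \ref{lem:local} conditionally on the earlier levels. It shows that
\begin{equation}\label{eq:level}
|y_l-y_{l+1}-f_{V_l}|\leq2^{l+1}t_l=\eta_{l+1}
\end{equation}
outside a random set $\cE_l$, and that
\[
\E|\cE_l|\leq\frac{2^{1-l}R}K,\qquad\E\size(V_l)\leq\frac{2^{-l}KR}{t_l^2}\leq c\,72^lKR.
\]
Let $\cE=\bigcup_{l<L}\cE_l$. Then $\E|\cE|\leq4R/K$.

\medskip\noindent\emph{Step 3: reassembling the digits.}
Let $W_L=\emptyset$. For $l<L$, let $W_l\subset\cC_l$ be the disjoint set that Lemma \ref{lem:merge} assigns to $V_l$ and $W_{l+1}$. Thus
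\[
f_{W_l}=[f_{V_l}+f_{W_{l+1}}]_{4\eta_{l+1}}\qquad\text{and}\qquad|W_l|\leq\sum_{l\leq l'<L}|T_{l'}|.
\]
We claim that on the event $\{\alpha^{(L)}=0\}$, for every $i\notin\cE$ and $0\leq l\leq L$,
\begin{equation}\label{eq:induct}
|f_{W_l}(i)-y_l(i)|\leq\eta_l,\qquad\text{and}\qquad f_{W_l}(i)\neq0\ \Longrightarrow\ |y_l(i)|>2\eta_{l+1}.
\end{equation}
This is trivial for $l=L$. If it holds for $l+1$, then by \eqref{eq:level}, $f_{V_l}(i)+f_{W_{l+1}}(i)$ is within $2\eta_{l+1}$ of $y_l(i)$. Thresholding at $4\eta_{l+1}$ gives both assertions for $l$, because $6\eta_{l+1}=\eta_l$.

Since $W_l$ is disjoint, \eqref{eq:induct} implies that on the same event,
\[
\size(W_l)\leq Z_l,\qquad\text{where}\quad Z_l=|\cE|+\big|\{i:|y(i)|>\eta_{l+1}\}\big|+\eta_{l+1}^{-2}\|y_l-y\|_2^2.
\]
By Lemma \ref{lem:merge}, on that event $\ell(W_0)+\size(W_0)/K$ is at most
\[
A=\frac{Z_0}K+\sum_{l<L}\Big(\lambda_l|T_l|+\log\Big(\frac2{\kappa_l}\Big)\sum_{l\leq l'<L}|T_{l'}|+\kappa_l\big(\size(V_l)+Z_{l+1}\big)\Big).
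\]

\medskip\noindent\emph{Step 4: choosing a realization.}
We have $\sum_l2^{-l}(\lambda_l+\log(2/\kappa_l))\leq c\log K$. By \eqref{eq:Tl}, the terms of $A$ that involve the sets $T_l$ have total expectation at most $cR\log K$. Next, by \eqref{eq:mart},
\[
\E Z_l\leq c\,72^lKR+\big|\{i:|y(i)|>6^{-l-1}\}\big|.
\]
Now $\sum_l6^{-3l}72^l<\infty$, and $\sum_l6^{-3l}1_{\{|t|>6^{-l-2}\}}\leq c\min\{|t|^3,1\}$ for every $t$. It follows that
\[
\E A\leq c\left(R\log K+\frac{\Psi(y)}K\right).
\]
By Markov's inequality, each of $A$, $|\cE|$ and $\sum_l|T_l|$ exceeds five times its mean with probability at most $1/5$. In view of \eqref{eq:Tl}, there is a realization in which none of them does and $\alpha^{(L)}=0$. For that realization take $W=W_0$.
\end{proof}

\subsection{The choice of signs}\label{sec:signs}

Set $M=\lceil K^{1/(k+1)}\rceil$, so that $20\leq M\leq K$ and $M^2\leq4K$. Fix an integer $J\geq1$ with $4^J\geq NM^2$. Let $\cC$ be the code of Proposition \ref{prop:encode} for $L=2J+3$.

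Define $G\colon\R\to\Z$ by setting $G(t)=0$ if $|t|\leq3$, and by rounding $t$ towards zero otherwise. Thus $|G(t)|\leq|t|$ and $|G(t)-t|\leq3$. Let $\mathcal D$ be the code obtained by applying Lemma \ref{lem:merge} to $2k$ copies of $\cC$, with $\kappa=1/K$ and with $F$ acting as $G$ on each coordinate. Its words take values in $\Z^k\times\Z^k$; they will record the coefficients at two consecutive resolutions. For $w\in\mathcal D$ and $W\subset\mathcal D$ put
\[
\Lambda(w)=\ell(w)+\log(4K)+\frac{|S_w|}K,\qquad\Lambda(W)=\sum_{w\in W}\Lambda(w).
\]

Let $\pi\colon\R^k\to[-M,M]^k$ be the coordinatewise nearest point map. Call $\varphi\colon\Z^k\times\Z^k\to\R$ \emph{admissible} if it has the form
\[
\varphi(a,b)=1_{\{\|a-2b\|_\infty\leq15\}}\;g\big(\pi(a),\pi(2b)\big)
\]
for some function $g$ with $g(0,0)=0$.

We use the Lov\'asz Local Lemma in the following form \cite[Lemma 5.1.1]{AS}. Let $(A_w)$ be finitely many events. Suppose that each $A_w$ is mutually independent of the other events outside a set $\Gamma(w)$. If $x_w\in[0,1)$ and
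\[
\PP(A_w)\leq x_w\prod_{w'\in\Gamma(w)}(1-x_{w'})\quad\text{for every }w,
\]
then none of the events occurs with probability at least $\prod_w(1-x_w)$.

\begin{Lemma}\label{lem:signs}
With probability at least $e^{-n/K}$, the signs $s=(s_i)$ of Theorem \ref{thm:core} have the following property. For every disjoint $W\subset\mathcal D$ and every admissible $\varphi$, the vector $u=\varphi\circ f_W$ satisfies
\[
|\inr{s,u}|\leq c\sqrt{M^{k-1}\Lambda(W)}\;\|u\|_2.
\]
\end{Lemma}

\begin{proof}
For $w\in\mathcal D$, the vectors $\varphi\circ f_w$ with $\varphi$ admissible form a linear space $H_w$ of vectors supported in $S_w$. Its dimension is at most the number of pairs $(\pi(a),\pi(2b))$ with $\|a\|_\infty\leq\|f_w\|_\infty$ and $\|a-2b\|_\infty\leq15$. Since $\|f_w\|_\infty\geq1$ and $M\leq K$, condition (C2) gives
\[
\dim H_w\leq31^k\big(3\min\{\|f_w\|_\infty,M\}\big)^k\leq93^kM^{k-1}\ell(w).
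\]

Let $A_w$ be the event that some unit vector $u\in H_w$ has $|\inr{s,u}|>c_1\sqrt{M^{k-1}\Lambda(w)}$. For a fixed unit vector, Hoeffding's inequality gives $\PP(|\inr{s,u}|>t)\leq2e^{-t^2/4}$. A union bound over a $\frac12$-net of the unit sphere of $H_w$, of cardinality at most $5^{\dim H_w}$, shows that
\[
\PP(A_w)\leq e^{-\Lambda(w)}
\]
if $c_1=c_1(k)$ is large enough.

The event $A_w$ depends only on those $\eps_l$ for which the pair $\{2l-1,2l\}$ meets $S_w$. Let $\Gamma(w)$ consist of the other words whose supports meet one of these pairs, and set $x_w=e^{-\ell(w)}/(4K)$. By (C1), $\sum_{w'\in\Gamma(w)}x_{w'}\leq2|S_w|/(4K)$. Since $1-x\geq e^{-2x}$ on $[0,\frac12]$,
\[
x_w\prod_{w'\in\Gamma(w)}(1-x_{w'})\geq x_we^{-|S_w|/K}=e^{-\Lambda(w)}.
\]
Again by (C1), $\sum_wx_w\leq2n/(4K)$. Hence, with probability at least $e^{-n/K}$, no $A_w$ occurs.

If $W$ is disjoint, then $\varphi\circ f_W=\sum_{w\in W}\varphi\circ f_w$, and the summands have disjoint supports. The claim follows from the Cauchy--Schwarz inequality.
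\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}

Fix signs as in Lemma \ref{lem:signs}, directions $\theta_1,\dots,\theta_k$, and $\Phi\in\cF_k$. Let $\xi(i)=(\inr{b_i,\theta_a})_{a\leq k}\in\R^k$. Then $\|\xi(i)\|_\infty\leq1$ and $\sum_i|\xi(i)|^2\leq kK$.

\medskip\noindent\emph{Step 1: the approximations.}
Apply Lemma \ref{lem:greedy} to each $\theta_a$. For $1\leq j\leq J$, the resulting integer vectors $\alpha_{j,a}$ have $\ell_1$ norm at most $2\cdot4^J=2^{L-2}$. Proposition \ref{prop:encode} therefore provides sets $W_{j,a}\subset\cC$ and exceptional sets, whose union over $a$ we denote by $\cE_j$. Let
\[
v_j(i)=\big(G(f_{W_{j,a}}(i))\big)_{a\leq k}\in\Z^k.
\]
For $j=0$ take all these sets to be empty, so that $v_0=0$.

If $i\notin\cE_j$, then $f_{W_{j,a}}(i)$ is within $2$ of the $a$-th coordinate of $2^j\xi(i)$. Hence, for such $i$,
\begin{equation}\label{eq:approx}
\|v_j(i)-2^j\xi(i)\|_\infty\leq5,\qquad\text{and}\qquad v_j(i)\neq0\ \Longrightarrow\ \|\xi(i)\|_\infty>2^{-j}.
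\end{equation}
By Lemma \ref{lem:merge}, for $1\leq j\leq J$ there is a disjoint $W_j\subset\mathcal D$ with $f_{W_j}=(v_j,v_{j-1})$. The estimates in that lemma and in Proposition \ref{prop:encode} give
\[
\Lambda(W_j)\leq c\sum_{a\leq k}\ \sum_{j'\in\{j-1,j\}}\left(\|\alpha_{j',a}\|_1\log K+\frac{\Psi(P\alpha_{j',a})}K\right).
\]
Thus, by Lemma \ref{lem:greedy},
\begin{equation}\label{eq:budget}
\sum_{j=1}^J4^{-j}\Lambda(W_j)\leq c\log K\qquad\text{and}\qquad\sum_{j=0}^J4^{-j}|\cE_j|\leq\frac cK.
\end{equation}

\medskip\noindent\emph{Step 2: the chain.}
Set $\xi_j=2^{-j}v_j$ and $\Phi_j(x)=\Phi(2^{-j}\pi(2^jx))$. The purpose of the truncation is to stop refining an entry once it is known to relative precision $1/M$. We have $|\Phi_j|\leq kM^24^{-j}$ and
\begin{equation}\label{eq:Lip}
|\Phi_j(x)-\Phi_j(x')|\leq c\min\{|x|+|x'|,\,M2^{-j}\}\,|x-x'|.
\end{equation}
Define
\[
u_j(i)=1_{\{\|v_j(i)-2v_{j-1}(i)\|_\infty\leq15\}}\big(\Phi_j(\xi_j(i))-\Phi_j(\xi_{j-1}(i))\big).
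\]
Then $u_j=\varphi_j\circ f_{W_j}$ for an admissible $\varphi_j$. By \eqref{eq:approx}, the indicator equals $1$ unless $i\in\cE_j\cup\cE_{j-1}$.

Let $D_j=\Phi_j-\Phi_{j+1}$. Since $\xi_0=0$ and $\Phi_1(\xi)=\Phi(\xi)$, summation by parts shows that at every index $i$,
\[
\Phi(\xi)-\sum_{j=1}^J\big(\Phi_j(\xi_j)-\Phi_j(\xi_{j-1})\big)=\sum_{j=1}^J\big(D_j(\xi)-D_j(\xi_j)\big)+\Phi_{J+1}(\xi)-\Phi_{J+1}(\xi_J).
\]
The function $D_j$ is $cM2^{-j}$-Lipschitz, and it vanishes when $\|x\|_\infty\leq M2^{-j-1}$. As $M\geq20$, it follows from \eqref{eq:approx} that for $i\notin\cE_j$,
\[
|D_j(\xi(i))-D_j(\xi_j(i))|\leq cM4^{-j}\,1_{\{\|\xi(i)\|_\infty>M2^{-j-2}\}}.
\]
The sum of the right-hand side over $j$ is at most $c|\xi(i)|^2/M$.

At an index in $\cE_j\cup\cE_{j-1}$, both the $j$-th term above and the effect of the indicator in $u_j$ are at most $cM^24^{-j}$. By the choice of $J$, the terms involving $\Phi_{J+1}$ add up to at most $k$ over all $i$. Using \eqref{eq:budget} and $M^2\leq4K$, we conclude that
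\begin{equation}\label{eq:error}
\sum_{i=1}^N\Big|\Phi(\xi(i))-\sum_{j=1}^Ju_j(i)\Big|\leq c\left(\frac KM+M^2\sum_{j=0}^J4^{-j}|\cE_j|+1\right)\leq c\,\frac KM.
\end{equation}

\medskip\noindent\emph{Step 3: the links.}
By \eqref{eq:Lip}, $|u_j(i)|\leq cM4^{-j}$ for every $i$. If $i\notin\cE_j\cup\cE_{j-1}$, then \eqref{eq:approx} and \eqref{eq:Lip} give the better estimate
\[
|u_j(i)|\leq c\,2^{-j}\min\{|\xi(i)|,M2^{-j}\}\,1_{\{|\xi(i)|>2^{-j}\}}.
\]
For every $t>0$ we have $\sum_{j:\,2^{-j}<t}\min\{t^2,M^24^{-j}\}\leq ct^2\log M$. Therefore,
\[
\sum_{j=1}^J4^j\|u_j\|_2^2\leq c\log M\sum_i|\xi(i)|^2+cM^2\sum_{j=0}^J4^{-j}|\cE_j|\leq cK\log K.
\]
By Lemma \ref{lem:signs}, the Cauchy--Schwarz inequality and \eqref{eq:budget},
\[
\sum_{j=1}^J|\inr{s,u_j}|\leq cM^{\frac{k-1}2}\Big(\sum_j4^{-j}\Lambda(W_j)\Big)^{1/2}\Big(\sum_j4^j\|u_j\|_2^2\Big)^{1/2}\leq cM^{\frac{k-1}2}\sqrt K\log K.
\]
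Both $K/M$ and $M^{(k-1)/2}\sqrt K$ are at most $cK^{k/(k+1)}$. Together with \eqref{eq:error}, this completes the proof. \qed

\subsection{Proofs of Theorems \ref{thm:KS} and \ref{thm:select}}

\begin{proof}[Proof of Theorem \ref{thm:KS}]
Apply Theorem \ref{thm:core} with $k=1$, $K=1/\delta$ and $b_i=x_i/\sqrt\delta$, and let $I=\{i:s_i=1\}$. For $\Phi\in\cF$, the function $\delta^{-1}\Phi(\sqrt\delta\,\cdot)$ is in $\cF$ as well. This gives \eqref{eq:KS.Phi} and the claim on the number of sets $I$.

The square of the left-hand side of \eqref{eq:KS.W} is $n$ times the squared $\mathcal W_2$ distance between the empirical measures of the two lists. Hence \eqref{eq:KS.W} follows from Lemma \ref{lem:W2}.
\end{proof}

For probability measures $\nu,\nu'$ on $\R^d$, let
\[
\mathsf D_k(\nu,\nu')=\sup\left|\int\Phi\big(\inr{x,\theta_1},\dots,\inr{x,\theta_k}\big)\,d(\nu-\nu')(x)\right|,
\]
where the supremum is over $\theta_1,\dots,\theta_k\in S^{d-1}$ and $\Phi\in\cF_k$. The case $k=1$ of the next statement is \eqref{eq:select.Phi}, and \eqref{eq:select.W} then follows from Lemma \ref{lem:W2}. Thus it proves Theorem \ref{thm:select}.

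\begin{Theorem}\label{thm:select.k}
Let $X$ be as in Theorem \ref{thm:select}, let $m\geq c_1(k)r^2$, and set $\Delta=r^2/m$. There is a measure $\nu=\frac1m\sum_{i=1}^m\delta_{x_i}$, with all $x_i$ in the support of $\mu$, for which
\[
\mathsf D_k(\nu,\mu)\leq c_2(k)\,\Delta^{\frac1{k+1}}\log\left(\frac1\Delta\right).
\]
\end{Theorem}

\begin{proof}
Assume that $\Delta\leq\frac12$ and set $\eta=\Delta^{1/(k+1)}\log(1/\Delta)$. The test functions in $\mathsf D_k$ are uniformly bounded and uniformly Lipschitz on $rB_2^d$. Hence the empirical measures of $\mu$ converge to $\mu$ in $\mathsf D_k$ almost surely. In particular, for some integer $h$ there is a list of $2^hm$ points of the support whose uniform measure $\nu_h$ satisfies $\mathsf D_k(\nu_h,\mu)\leq\eta$.

Suppose that $l\geq1$, that $\nu_l$ is uniform on a list of $2^lm$ points $x_i$, and that $\mathsf D_k(\nu_l,\mu)\leq1$. The square of the first coordinate belongs to $\cF_k$, so the marginals of $\nu_l$ have second moments at most $2$. Theorem \ref{thm:core} therefore applies to $b_i=x_i/r$ with $K_l=2^{l+1}/\Delta$. Let $\nu_{l-1}$ be uniform on the $2^{l-1}m$ points with $s_i=1$. Since $\nu_{l-1}-\nu_l=\frac1{2^lm}\sum_is_i\delta_{x_i}$, rescaling gives
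\[
\mathsf D_k(\nu_{l-1},\nu_l)\leq\frac{r^2}{2^lm}\,cK_l^{\frac k{k+1}}\log K_l=2cK_l^{-\frac1{k+1}}\log K_l.
\]
The sum of these bounds over all $l\geq1$ is at most $c'\eta$. If $c_1(k)$ is large enough, then $(1+c')\eta\leq1$, and the condition $\mathsf D_k(\nu_l,\mu)\leq1$ persists at every step. The measure $\nu=\nu_0$ has the required properties.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsubsection*{The number of points}

If $\mu$ is isotropic and $m<d$, then some $\theta\in S^{d-1}$ is orthogonal to $x_1,\dots,x_m$, and $\SW_2(\nu,\mu)\geq1$. So the number of points in Question \ref{qu:main} has the right order. The dependence on $r$ is already visible on the line.

\begin{Example}
Let $X=\pm r$ with probability $1/(2r^2)$ each, and $X=0$ otherwise. Let $m\leq r^2/4$. If all the selected points are $0$, then $\mathcal W_2(\nu,\mu)=1$. Otherwise the second moment of $\nu$ is at least $r^2/m\geq4$, and $\mathcal W_2(\nu,\mu)\geq2-1=1$.
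\end{Example}

\subsubsection*{The error}

The next two examples involve only $\Phi(t)=t^2$. Let $e_0,e_1,e_2,\dots$ be orthonormal.

\begin{Example}
Let $\delta=1/(2n)$ and $x_i=\sqrt{\delta/2}\,(e_0+e_i)$ for $1\leq i\leq2n$. Then $\|x_i\|_2^2=\delta$, and the Gram matrix has norm $(2n+1)/(4n)\leq1$. Given signs with $\sum_is_i=0$, set $\theta=(e_0+\sqrt\delta\sum_is_ie_i)/\sqrt2$. Then
\[
\sum_is_i\inr{x_i,\theta}^2=\frac\delta4\sum_is_i\big(1+s_i\sqrt\delta\big)^2=\frac{\sqrt\delta}2.
\]
Thus \eqref{eq:KS.Phi} is sharp up to the logarithm.
\end{Example}

\begin{Example}
Let $\mu$ be uniform on $\{(e_0+e_i)/\sqrt2:1\leq i\leq2m\}$, so that $r=1$ and $\Delta=1/m$. Let $\nu$ be any probability measure carried by the points indexed by a set $I$ with $|I|=m$. Put
\[
\theta_\pm=\frac1{\sqrt2}\Big(e_0\pm\frac1{\sqrt m}\sum_{i\in I}e_i\Big).
\]
The function $\inr{x,\theta_+}^2-\inr{x,\theta_-}^2$ has mean $\sqrt\Delta$ under $\nu$ and mean $\sqrt\Delta/2$ under $\mu$. In one of the two directions, the second moments therefore differ by at least $\sqrt\Delta/4$. Hence \eqref{eq:select.Phi} is sharp up to the logarithm, even if weights are allowed.

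All the marginals here take values in $[-1,1]$, so it also follows that $\SW_2(\nu,\mu)\geq\sqrt\Delta/8$.
\end{Example}

\section{Variations on a theme}\label{sec:variations}

\subsubsection*{Marginals of higher dimension}

For a subspace $H\subset\R^d$, let $\mu^H$ be the image of $\mu$ under the orthogonal projection onto $H$. Apply Theorem \ref{thm:select.k} and Lemma \ref{lem:W2}, taking $\theta_1,\dots,\theta_k$ to be an orthonormal basis of $H$. This gives the following.

\begin{Corollary}
In the setting of Theorem \ref{thm:select.k},
\[
\sup_{\dim H=k}\mathcal W_2(\nu^H,\mu^H)\leq c(k)\,\Delta^{\frac1{2k+2}}\log^{1/2}\left(\frac1\Delta\right).
\]
\end{Corollary}

Thus, for every fixed $k$, the answer to Question \ref{qu:main} remains positive for all $k$-dimensional marginals at once. We have not tried to optimize the exponent for $k\geq2$.

\subsubsection*{Unbounded random vectors}

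For an isotropic random vector $X$ and $0<u\leq\frac12$, let
\[
\zeta(u)=\sup\left\{\E\inr{X,\theta}^21_A:\ \theta\in S^{d-1},\ \PP(A)\leq u\right\}.
\]

\begin{Corollary}
There are absolute constants $c_1,c_2$ for which the following holds. If $m\geq c_1d/u$, then there are $m$ points in the support of $\mu$ whose uniform measure $\nu$ satisfies
\[
\SW_2(\nu,\mu)\leq c_2\left(\sqrt{\zeta(u)+u}+\Big(\frac d{um}\Big)^{1/4}\log^{1/2}\Big(\frac{2um}d\Big)\right).
\]
\end{Corollary}

\begin{proof}
The event $A=\{\|X\|_2^2>d/u\}$ has probability at most $u$. Let $\mu'$ be the law of $X$ conditioned on $A^c$. Its marginals have second moments at most $2$.

Let $X'=X$ on $A^c$, and on $A$ let $X'$ be an independent draw from $\mu'$. Then $X'$ has law $\mu'$, and $\E\inr{X-X',\theta}^2\leq2\zeta(u)+4u$ for every $\theta\in S^{d-1}$. It remains to apply Theorem \ref{thm:select} to $X'/\sqrt2$, with $r^2=d/(2u)$.
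\end{proof}

Hence $O(d)$ points suffice, at any fixed accuracy, for every family of isotropic measures whose squared marginals are uniformly integrable. The rate at which $\zeta(u)$ tends to zero affects only the constant.

\subsubsection*{Sampling in spaces of functions}

Let $(\Omega,\lambda)$ be a probability space and let $E\subset L_2(\lambda)$ be a $d$-dimensional space of real functions. Assume that
\[
|f(\omega)|\leq\sqrt{Rd}\,\|f\|_{L_2}\quad\text{for all }f\in E\text{ and }\omega\in\Omega.
\]
This holds, for instance, when $E$ is spanned by orthonormal functions that are bounded by $\sqrt R$. Apply Theorem \ref{thm:select} to the vector formed by an orthonormal basis of $E$. The proof selects its points from a sample, so they are values of that vector at points of $\Omega$.

\begin{Corollary}
For every $m\geq c_1Rd$ there are $\omega_1,\dots,\omega_m\in\Omega$ such that every $f\in E$ satisfies
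\[
\mathcal W_2\Big(\frac1m\sum_{i=1}^m\delta_{f(\omega_i)},\ \lambda\circ f^{-1}\Big)\leq c_2\Big(\frac{Rd}m\Big)^{1/4}\log^{1/2}\Big(\frac m{Rd}\Big)\,\|f\|_{L_2}.
\]
\end{Corollary}

For trigonometric polynomials with $d$ arbitrary frequencies, it was shown in \cite{NOU} that $O(d)$ equally weighted points suffice to recover the $L_2$ norm up to constant factors. The corollary shows that the same number of points can be made to recover the distribution of each such polynomial.

\end{document}
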